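\documentclass[a4paper, 10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{theorem}

\newenvironment{proof}{\par \noindent{\bf Proof: }} {\nopagebreak \hspace{\stretch{1}} $\Box$ \par \mbox{}}
\newcommand{\noproof}{\hspace{\stretch{1}} $\Box$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\uE}{\underline{E}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Positive scalar curvature and the image of the assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

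\maketitle

\section*{Abstract}
We show that every class in the real equivariant $K$-homology of a proper action is represented by a spin orbifold with no coefficient bundle and with singular set of codimension at least four. It follows that the image of Stolz's index map contains, after Bott stabilisation, the image of the Baum--Connes assembly map. This proves the surjectivity half of Stolz's conjecture, integrally, for every group whose assembly map is surjective.

Keywords: Positive scalar curvature, Assembly map, Equivariant $KO$-homology

AMS 2020 Mathematics Subject Classification: 19K35, 19K56, 53C21, 57R85

\tableofcontents

\section{Introduction}

Metrics of positive scalar curvature on high-dimensional closed spin manifolds with fundamental group $G$ are classified up to concordance by certain bordism groups $R_n(G)$, introduced by Stolz. Most of what is known about these groups comes from an index homomorphism
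$$\theta \colon R_n(G)\rightarrow KO_n(C^\ast G).$$
Let $B$ be a Bott manifold, that is, a closed spin $8$-manifold with $\hat A$-genus one. Multiplication by $B$ corresponds under $\theta$ to Bott periodicity, and Stolz conjectured that the resulting map
$$\theta \colon R_n(G)[B^{-1}] = \varinjlim_k R_{n+8k}(G)\rightarrow KO_n(C^\ast G)$$
is an isomorphism; see \cite{St1,RS}.

This article concerns surjectivity. The classes one can hope to reach geometrically are those in the image of the Baum--Connes assembly map
$$\mu \colon KO_n^G(\uE G)\rightarrow KO_n(C^\ast G).$$
If $G$ is torsion-free, these classes are stably indices of closed spin manifolds, by \cite{HH}; see \cite{ERW} for much finer results in that case. When $G$ has torsion, closed manifolds are not enough. Further classes were constructed from lens spaces in \cite{BG,WY,BZ}, and the strongest result known to us is the following consequence of the work of Xie, Yu and Zeidler \cite{XYZ}.

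\begin{theorem} \label{rational}
Every element of the image of $\mu$ has a non-zero multiple in the image of $R_n(G)[B^{-1}]$ under $\theta$.
\end{theorem}

This says nothing about divisibility, or about torsion classes. Its proof splits the source of $\mu$ by means of the equivariant Chern character, and no such splitting is available integrally.

The obstacle can be described geometrically. A cycle for $KO_n^G(\uE G)$ consists of a spin manifold with a proper action of $G$, together with a coefficient bundle. A cycle for $R_n(G)$ has a free action and no coefficient bundle. In the absence of a group action one can trade a bundle for zero sets of sections, but equivariant sections cannot in general be made transverse.

Our approach to this difficulty has a loose parallel in the work of Mitchener \cite{Mit}. There the analytic assembly map is written as a natural map out of an excisive functor, and is then recognised, following Weiss and Williams \cite{WW}, from its value at a point. (For groups with torsion, see \cite{DL,Kr}.) In our setting, naturality of assembly lets us move a class onto a manifold without changing its index. We then attach to each vector bundle a geometric operation that is natural in the base, and identify it by evaluating at a point. The operation takes a hypersurface in a tower of projective bundles, chosen so that equivariant transversality holds, and divides it by a free antiholomorphic involution. The involution removes a factor of two which would otherwise be lost. The outcome is the following result.

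\begin{theorem} \label{cycles}
Let $G$ be a countable group, let $X$ be a proper $G$-$CW$-complex, and let $x\in KO_n^G(X)$. For all sufficiently large $d\equiv n \bmod 8$ there are a $d$-dimensional spin manifold $Z$ without boundary, with a proper cocompact action of $G$ preserving the spin structure, and a $G$-map $f\colon Z\rightarrow X$, such that $f_\ast [Z]=x$ and the fixed set of every non-trivial element of $G$ has codimension at least four.
\end{theorem}

A neighbourhood of the singular set of such a manifold carries a metric of positive scalar curvature, and its complement is a cycle for Stolz's group. This leads to our main theorem, in which $C^\ast G$ may be either the maximal or the reduced real group $C^\ast$-algebra.

\begin{theorem} \label{main}
Let $G$ be a countable group. Then the image of
$$\theta \colon R_n(G)[B^{-1}]\rightarrow KO_n(C^\ast G)$$
contains the image of $\mu$. In particular, $\theta$ is surjective whenever $\mu$ is.
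\end{theorem}

The reduced assembly map is an isomorphism for all groups with the Haagerup property \cite{HK} and all hyperbolic groups \cite{MY}; see \cite{Sch} for the passage to real $K$-theory. To our knowledge theorem \ref{main} is new even for finite groups.

The theorem has limits. It says nothing about injectivity of $\theta$, or about Stolz's twisted groups for non-spin manifolds, and unlike \cite{XYZ} it gives no explicit range of dimensions. Also, the recent preprints \cite{OAI,Yu} give groups for which the complex reduced assembly map is not surjective, and we make no claim about classes outside the image of $\mu$.

Section \ref{prelim} collects background material. Theorem \ref{cycles} is proved in section \ref{nobundle}, and the metrics are built in section \ref{psc}. The last section contains the proof of theorem \ref{main}, with applications to concordance classes and higher rho-invariants.

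\section*{Acknowledgements}
Several ingredients are adapted from earlier work. Geometric cycles for proper actions, and the idea of replacing a complex by a manifold, are found in \cite{BHS,EM2}. Quotients of Calabi--Yau manifolds by free antiholomorphic involutions appear in \cite{Mc}. Section \ref{psc} is a version of the surgery construction of Gromov and Lawson \cite{GL}, in the forms given to it by Gajer \cite{Ga} and B\'erard Bergery \cite{BB}, with a cut-off argument of the kind used in \cite{BH}. The cutting and pasting in section \ref{assembly} is the argument of \cite{Bu}.

\section{Preliminaries} \label{prelim}

Here we fix conventions and state the standard results on which the proofs depend.

\subsection{Proper actions}

Throughout, $G$ is a countable discrete group. A {\em $G$-manifold} is a smooth manifold, possibly with boundary, with a smooth proper action of $G$ that has compact quotient. It is {\em closed} if its boundary is empty. Maps, bundles and metrics are equivariant, and a spin structure includes a lift of the action. A $G$-manifold is a finite proper $G$-$CW$-complex, and has only finitely many conjugacy classes of stabilisers.

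We write $kV$ for the direct sum of $k$ copies of a bundle $V$, and $L^k$ for a tensor power of a line bundle. A $G$-vector bundle is {\em faithful} if each stabiliser acts faithfully on the corresponding fibre. The next result is due to L\"uck and Oliver \cite{LO}; see \cite{EM1} for the comparison with Kasparov's groups.

\begin{theorem} \label{LO}
Let $X$ be a finite proper $G$-$CW$-complex. Then $X$ carries a faithful real $G$-vector bundle, and $KO_G^0(X)$ is the Grothendieck group of real $G$-vector bundles on $X$.
\noproof
\end{theorem}

\begin{lemma} \label{retract}
A finite proper $G$-$CW$-complex $X$ is an equivariant retract of a closed spin $G$-manifold, whose dimension can be prescribed modulo $8$.
\end{lemma}

\begin{proof}
Choose a faithful Euclidean bundle on $X$. After adding trivial summands, it has constant rank $k$. Let $P$ be its orthonormal frame bundle. The groups $G$ and $O(k)$ each act freely on $P$, and $P/G$ is a finite $O(k)$-$CW$-complex. Hence $P/G$ is an equivariant neighbourhood retract in a representation of $O(k)$; see \cite[section 5.2]{tD}. Shrinking the neighbourhood, we can take it to be a compact invariant manifold with boundary.

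Pull the covering $P\rightarrow P/G$ back to this neighbourhood. We obtain a manifold which retracts $G\times O(k)$-equivariantly onto $P$, and on which $O(k)$ therefore acts freely. Its quotient by $O(k)$ is a $G$-manifold retracting onto $X$. The double, $M_1$, of this quotient is closed and also retracts onto $X$.

The sphere bundle of $3TM_1\oplus \R$ has a section, and so retracts onto $M_1$. Its tangent bundle is stably the pull-back of $4TM_1$. This bundle is spin, because the diagonal homomorphism $O(l)\rightarrow SO(4l)$ factors through the simply connected group $Sp(l)$. Finally, we adjust the dimension by taking the product with a sphere.
\end{proof}

\subsection{$K$-homology}

For a proper $G$-$CW$-complex $X$, the group $KO_n^G(X)$ is the direct limit of the real Kasparov groups $KKO_n^G(C_0(X'),\R )$ over finite $G$-subcomplexes $X'$. Degrees are read modulo $8$. The assembly map $\mu \colon KO_n^G(X)\rightarrow KO_n(C^\ast G)$ is natural in $X$; see \cite{BCH}.

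The Dirac operator of a closed spin $G$-manifold $M$ of dimension $n$ defines a class $[M]\in KO_n^G(M)$. Reversing the orientation changes its sign, and the projection $M\times B\rightarrow M$ sends $[M\times B]$ to $[M]$. We need three further properties, for which see \cite[section 4]{Kas} and \cite{EM2}.

\begin{itemize}

\item[(a)] Cap product with $[M]$ is an isomorphism $KO_G^0(M)\rightarrow KO_n^G(M)$.

\item[(b)] Let $i\colon Z\rightarrow M$ be the inclusion of a closed invariant submanifold whose normal bundle is spin of rank $8$. Give $Z$ the induced spin structure, and let $\xi \in KO_G^0(M)$ be the extension by zero of the Thom class. Then $i_\ast [Z]=\xi \cap [M]$.

\item[(c)] A smooth equivariant fibre bundle $\pi$, with compact spin fibres of dimension divisible by $8$, has a family index map $\pi_!$ which commutes with pull-back. For such a bundle $\pi \colon M'\rightarrow M$ we have $\pi_\ast (\xi \cap [M'])=\pi_! (\xi )\cap [M]$.

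\end{itemize}

Let $K$ be a compact Lie group and $P\rightarrow M$ a $G$-equivariant principal $K$-bundle. For a $K$-space $S$ write $S_P=P\times_K S$, and use the same subscript for associated bundles and $K$-theory classes. The operations we consider are determined by their values at a point, in the following sense.

\begin{proposition} \label{point}
Let $S$ be a compact spin $K$-manifold without boundary, of dimension divisible by $8$. Let $\xi \in KO_K^0(S)$ have index $a\in RO(K)$. Then the projection $\pi \colon S_P\rightarrow M$ satisfies
$$\pi_\ast (\xi_P\cap [S_P])=a_P\cap [M].$$
\end{proposition}

\begin{proof}
Under the isomorphism $KO_G^0(M)\cong KO_{G\times K}^0(P)$, the class $\pi_!(\xi_P)$ corresponds to the index of the family $P\times S\rightarrow P$. This family is pulled back from a point, where its index is $a$. So $\pi_!(\xi_P)=a_P$, and property (c) applies.
\end{proof}

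\subsection{Indices and Stolz's groups} \label{indices}

Let $X$ be a complete spin manifold of dimension $n$, with a proper isometric action of $G$ preserving the spin structure. In this subsection the quotient need not be compact. Complete the compactly supported sections of the Clifford-linear spinor bundle in the inner product
$$\langle s,s'\rangle =\sum_{g\in G}(s,gs')_{L^2}\, g$$
to obtain a Hilbert $C^\ast G$-module ${\cal E}(X)$. The Dirac operator is a regular self-adjoint operator on ${\cal E}(X)$. If the scalar curvature is uniformly positive outside a cocompact set, this operator is Fredholm, and its index $\ind (X)\in KO_n(C^\ast G)$ has the following properties.

\begin{itemize}

\item[(d)] It is unchanged when we add to the operator an invariant, odd, self-adjoint, Clifford-linear bundle endomorphism with cocompact support.

\item[(e)] It is zero if the scalar curvature is uniformly positive everywhere.

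\item[(f)] It is $\mu [X]$ if $X/G$ is compact.

\end{itemize}

See \cite{Bu,St2} for free actions and \cite{BCH,Guo} for proper ones.\footnote{Finite stabilisers make no difference to the analysis. Over an orbifold chart $O/H$ of $X/G$, the module ${\cal E}(X)$ is the $H$-invariant summand of the module of spinors on $O$ with coefficients in $C^\ast G$.}

\begin{definition}
The group $R_n(G)$ consists of bordism classes of triples $(W,f,g)$, where $W$ is a compact spin $n$-manifold, $f\colon W\rightarrow BG$ is a map, and $g$ is a metric of positive scalar curvature on $\partial W$. To define $\theta (W,f,g)$, extend $g$ over $W$ as a product near the boundary, attach the cylinder $\partial W\times [0,\infty )$, and take the index of the $G$-covering classified by $f$.
\end{definition}

The bordism relation is described in \cite{St2,RS}. We will only need to produce cycles.

\section{Cycles without Coefficient Bundles} \label{nobundle}

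In this section we prove theorem \ref{cycles}. The first two subsections construct a model over a point and compute its index. The third spreads the model over a $G$-manifold.

\subsection{Real Bundles}

Let $\tilde Y$ be a compact manifold with an action of a compact Lie group $K$, and let $\tau$ be a free involution commuting with $K$. Put $Y=\tilde Y/\tau$. A {\em Real bundle} is a complex $K$-vector bundle $V$ on $\tilde Y$ with a conjugate-linear involution that covers $\tau$ and commutes with $K$. The quotient $V/\tau$ is a real $K$-vector bundle on $Y$, which we also denote by $V$.

\begin{lemma} \label{spin}
Let $V$ be a Real bundle of complex rank $4k$, and let $\Theta$ be a Real line bundle with an isomorphism $\Theta^2\cong \det V$ of Real bundles. Then $V/\tau$ has a $K$-equivariant spin structure, whose pull-back to $\tilde Y$ is the one defined by the square root $\Theta$.
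\end{lemma}

\begin{proof}
Consider the connected group
$$\tilde U=\{ (a,z)\in U(4k)\times U(1)\ |\ \det a=z^2\} ,$$
with its standard homomorphism $j\colon \tilde U\rightarrow Spin(8k)$. Choose compatible invariant Hermitian metrics. Pairs consisting of a unitary frame of $V$ and a square root in $\Theta$ of its determinant form a $K$-equivariant principal bundle over $Y$. Its structure group is $\tilde U\rtimes \Z /2$, where $\Z /2$ acts by complex conjugation, and $V/\tau$ is associated to the representation $\C^{4k}$. It suffices to lift this representation to $Spin(8k)$.

Conjugation on $\C^{4k}$ lifts to a product $\hat c$ of $4k$ orthonormal vectors in the Clifford algebra, and $\hat c^2=1$. The homomorphisms sending $(a,z)$ to $\hat c\, j(a,z)\hat c^{-1}$ and to $j(\bar a,\bar z)$ cover the same homomorphism to $SO(8k)$. They are equal because $\tilde U$ is connected. So $j$ and $\hat c$ define the required lift.
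\end{proof}

\subsection{The Model at a Point} \label{model}

Fix positive integers $r$, $w$ and $e$, and let $K=O(r)\times O(w)$. Choose $c\geq 2$ so that
$$u=2w+c+1$$
is divisible by $e$. Then choose $b\geq 0$ so that
$$m=r+b+u-1\equiv 1 \bmod 4.$$

Write ${\mathbb P}(V)$ for the space of lines in $V$, and ${\cal O}(1)$ for the dual of its tautological bundle. Let
$$Q={\mathbb P}(\C^r)\times \C P^1\times \C P^b,$$
where $K$ acts on the first factor through $O(r)$ and trivially on the others. Let $\Lambda$ be the pull-back of ${\cal O}(1)$ from the first factor. Define an antiholomorphic involution $\tau$ of $Q$ to be complex conjugation on the first and third factors, and the antipodal map $[z_0:z_1]\mapsto [-\bar z_1:\bar z_0]$ on the second. Then $TQ$ and $\Lambda$ are Real bundles. So is the bundle
$$U=(\det TQ\otimes \Lambda^2)^{-1}\oplus \C^w\oplus \C^w\oplus \C^c$$
of rank $u$, where $K$ acts on $\C^w$ through $O(w)$ and trivially on $\C^c$.

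\begin{definition}
Let $\tilde Y={\mathbb P}(U)$, a compact complex $K$-manifold of dimension $m$, with the induced involution $\tau$. Let $Y=\tilde Y/\tau$. Let $L$ be the Real line bundle ${\cal O}(u)$ of the projective bundle $\tilde Y\rightarrow Q$.
\end{definition}

The antipodal map has no fixed points, and $K$ acts trivially on $\C P^1$. Hence
\begin{equation} \label{free}
k\tau \textrm{ has no fixed point on } \tilde Y, \textrm{ for any } k\in K.
\end{equation}

By the Euler sequence, the vertical tangent bundle of $\tilde Y\rightarrow Q$ has determinant $L\otimes \det U$. Since the square of the determinant character of $O(w)$ is trivial, we have $\det U=(\det TQ\otimes \Lambda^2)^{-1}$. We thus obtain an isomorphism of holomorphic Real bundles
\begin{equation} \label{det}
\det T\tilde Y\cong L\otimes \Lambda^{-2}.
\end{equation}

\begin{lemma} \label{isotropy}
Suppose that $k=(k_1,k_2)\in K$ satisfies $k^e=1$ and fixes a point $y\in Y$. Then $k$ acts trivially on $L_y$. If $k_2\neq 1$, the subspace of $T_yY$ fixed by $k$ has codimension at least four.
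\end{lemma}

\begin{proof}
By (\ref{free}), the element $k$ fixes each lift of $y$ to $\tilde Y$. Such a lift is a line $\ell$ in a fibre $U_q$, and $k$ acts on $\ell$ by an $e$th root of unity. Since $e$ divides $u$, it acts trivially on $L_y$.

Suppose $k_2\neq 1$. The $1$-eigenspace of $k$ in $U_q$ has complex codimension at least two, because of the summand $\C^w\oplus \C^w$. So does every other eigenspace, because of the summand $\C^c$. Therefore the fixed subspace of $\mathrm{Hom}(\ell ,U_q/\ell )\subseteq T_yY$ has real codimension at least four.
\end{proof}

The Real bundles $T\tilde Y\oplus 3L$ and $4L$ have ranks $m+3$ and $4$. By (\ref{det}) their determinants have the Real square roots $L^2\otimes \Lambda^{-1}$ and $L^2$. So lemma \ref{spin} gives equivariant spin structures on the bundles $TY\oplus 3L$ and $4L$ over $Y$.

Let $S$ be the sphere bundle of $3L\oplus \R$ over $Y$, regarded as the fibrewise one-point compactification of $3L$. It is a spin $K$-manifold of dimension $2m+6$, which is divisible by $8$. Pull back the Thom class of $4L$ along the proper map
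$$3L\rightarrow L\oplus 3L, \qquad v\mapsto (0,v),$$
and extend by zero. This defines a class $\xi \in KO_K^0(S)$.

\begin{proposition} \label{index}
The index of $\xi$ is $\pm [\R^r]\in RO(K)$.
\end{proposition}

\begin{proof}
Complexification $RO(K)\rightarrow R(K)$ is injective, so we may work with complex indices. We first compute on the double cover $\tilde S$, where the class is supported in the complex manifold given by the total space of $3L$ over $\tilde Y$. We ignore an overall sign coming from orientation conventions.

The spin Dirac operator of this complex manifold is the Dolbeault operator twisted by $L^{-2}\otimes \Lambda$. The complexified spin Thom class of $4L$ is its Koszul class multiplied by $L^2$. The Koszul class of $4L$ pulls back to $1-L^{-1}$ times the Koszul class of $3L$, and the latter is the direct image of $1$ under the zero section. Hence the index on $\tilde S$ is the difference of holomorphic Euler characteristics
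$$\chi (\tilde Y,\Lambda )-\chi (\tilde Y,\Lambda \otimes L^{-1})\in R(K).$$

Since $\tilde Y\rightarrow Q$ is a projective bundle, the cohomology of $\Lambda$ on $\tilde Y$ is its cohomology on $Q$. This is $(\C^r)^\ast \cong \C^r$, concentrated in degree zero. By (\ref{det}), the bundle $\Lambda \otimes L^{-1}$ is the product of $\Lambda^{-1}$ with the canonical bundle. As $m$ is odd, Serre duality gives $\chi (\tilde Y,\Lambda \otimes L^{-1})=-[\C^r]$. So the index on $\tilde S$ is $2[\C^r]$.

The spin structure and the class on $\tilde S$ are pulled back from $S$. The index on $\tilde S$ is therefore a virtual representation of $K\times \langle \tau \rangle$, whose $\tau$-invariant part is the index on $S$. By (\ref{free}) and the fixed point theorem of Atiyah and Segal \cite{AS}, its character vanishes at every element $k\tau$. So the invariant part has half of the character of $2[\C^r]$.
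\end{proof}

\subsection{Hypersurfaces}

\begin{proposition} \label{hyper}
Let $M$ be a closed spin $G$-manifold and $E$ a real $G$-vector bundle on $M$ of constant rank $r\geq 1$. Then there are a closed spin $G$-manifold $Z$, with $\dim Z\equiv \dim M \bmod 8$, and a $G$-map $f\colon Z\rightarrow M$ such that
$$f_\ast [Z]=[E]\cap [M]$$
and the fixed set in $Z$ of each non-trivial element of $G$ has codimension at least four.
\end{proposition}

\begin{proof}
Choose a faithful real bundle $F$ on $M$, of constant rank $w\geq 1$, and a common multiple $e$ of the orders of the stabilisers. Form the model of subsection \ref{model} for $r$, $w$ and $e$. Let $P$ be the principal $K$-bundle of pairs of orthonormal frames of $E$ and $F$. We obtain closed $G$-manifolds $Y_P\subseteq S_P$, the second of which is spin, and a bundle $L_P$ of real rank two on $Y_P$.

An element $g\in G$ which fixes a point of $Y_P$ acts on the fibre through that point as an element $k=(k_1,k_2)\in K$ with $k^e=1$. Since $F$ is faithful, $k_2\neq 1$ whenever $g\neq 1$. By lemma \ref{isotropy}, all stabilisers act trivially on the fibres of $L_P$.

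Averaging over a stabiliser and translating by $G$ now shows that every vector in $L_P$ is a value of a smooth invariant section. By cocompactness, some finite-dimensional space of invariant sections spans every fibre. By Sard's theorem this space contains a section $s$ transverse to zero. Put
$$Z=s^{-1}(0).$$
This is a closed $G$-manifold of dimension $\dim M+2m-2$, which is congruent to $\dim M$ modulo $8$.

At a point $z\in Z$, the tangent space of $Y_P$ is the sum of $T_zZ$ and a trivial representation of the stabiliser. So fixed sets have the same codimension in $Z$ as in $Y_P$. For $g\neq 1$ this is at least four, by lemma \ref{isotropy}.

The normal bundle of $Z$ in $S_P$ is $4L_P$, so $Z$ inherits a spin structure. Consider the proper maps
$$3L_P\rightarrow L_P\oplus 3L_P, \qquad (y,v)\mapsto (y,ts(y),v), \qquad 0\leq t\leq 1.$$
For $t=1$ the map is transverse to the zero section, with inverse image $Z$, so it pulls the Thom class of $4L_P$ back to the Thom class of $Z$. For $t=0$ it pulls the same class back to $\xi_P$. By property (b), the image of $[Z]$ in $KO_\ast^G(S_P)$ is $\xi_P\cap [S_P]$.

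Let $f\colon Z\rightarrow M$ be the projection. Propositions \ref{point} and \ref{index} give
$$f_\ast [Z]=\pm [P\times_K\R^r]\cap [M]=\pm [E]\cap [M].$$
We correct the sign, if necessary, by reversing the orientation of $Z$.
\end{proof}

\noindent
{\bf Proof of theorem \ref{cycles}: }
We can assume that $X$ is finite. By lemma \ref{retract} there are a closed spin $G$-manifold $M$, with $\dim M\equiv n \bmod 8$, and $G$-maps $i\colon X\rightarrow M$ and $p\colon M\rightarrow X$ with $pi=1$. By property (a) and theorem \ref{LO},
$$i_\ast x=([E]-[E'])\cap [M]$$
for real $G$-vector bundles $E$ and $E'$. We may take their ranks to be positive.

Apply proposition \ref{hyper} to $E$ and $E'$ over each of the finitely many components of $M/G$. Reverse the orientation of the manifolds obtained from $E'$. Multiply all of the manifolds by powers of $B$, so that they have a common dimension $d$; this is possible for every sufficiently large $d\equiv n \bmod 8$. Their disjoint union represents $i_\ast x$. Composing with $p$ gives a representative of $x$.
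\noproof

\section{Positive Scalar Curvature near the Singular Set} \label{psc}

We now construct the metrics. Since we need an equivariant metric on a whole neighbourhood of the singular set, and a product near its boundary, we give the details. All estimates are uniform by cocompactness.

\subsection{Doubles}

The double $DN$ of a $G$-manifold $N$ carries an action of $G\times \Z /2$, in which $\Z /2$ has fixed set $\partial N$.

\begin{definition}
A metric on $DN$ is {\em doubly positive} if it is invariant under $G\times \Z /2$, has positive scalar curvature, and restricts to a metric of positive scalar curvature on $\partial N$.
\end{definition}

\begin{lemma} \label{collar}
If $DN$ has a doubly positive metric, then $N$ has an invariant metric of positive scalar curvature which is a product near the boundary.
\end{lemma}

\begin{proof}
Near $\partial N$ write the metric as $g=dt^2+g_t$. The family $g_t$ is even in $t$, so $g_t=g_0+t^2h_t$ with $h_t$ smooth. Given a small $\varepsilon >0$, choose a function $\psi (t)$ with values in $[0,1]$, equal to $0$ near $t=0$ and to $1$ for $t\geq \varepsilon$, such that $|t\psi'|+|t^2\psi''|\leq \varepsilon$. A slowly varying function of $\log t$ will do. Replace $g_t$ by $\hat g_t=g_0+\psi (t)t^2h_t$.

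For $0\leq t\leq \varepsilon$, the metric $\hat g_t$ is within $O(\varepsilon )$ of $g_0$ in the $C^2$-norm on $\partial N$. Its first derivative in $t$ is $O(\varepsilon )$, and its second is $2\psi h_0+O(\varepsilon )$. Hence
\begin{align*}
\scal (dt^2+\hat g_t) & =\scal (g_0)-2\psi \tr h_0+O(\varepsilon ) \\
& =(1-\psi )\scal (g_0)+\psi \scal (g)|_{t=0}+O(\varepsilon ),
\end{align*}
which is positive when $\varepsilon$ is small.
\end{proof}

\subsection{Surgery}

Let $X$ be a closed Riemannian $G$-manifold, and let $r$ be the distance from a closed invariant submanifold $A$. Let $\gamma$ be a smooth curve in the $(r,t)$-plane which comes in from infinity along the $r$-axis, leaves it at a small value of $r$, and ends as the ray $r=\varepsilon$ parallel to the $t$-axis. Put
$$X_\gamma =\{ (x,t)\in X\times \R \ |\ (r(x),t)\in \gamma \} .$$
This hypersurface is a copy of $X\setminus A$, whose end is a cylinder over the tube $r=\varepsilon$.

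\begin{lemma} \label{bend}
Suppose we are given finitely many such pairs $(X,A)$, where $X$ has positive scalar curvature and $A$ has codimension at least three. Then there is a single curve $\gamma$, with $\varepsilon$ as small as we wish, such that every $X_\gamma$ has positive scalar curvature.
\end{lemma}

\begin{proof}
Parametrise $\gamma$ by arc length, with $r'=-\cos \varphi$ and $t'=\sin \varphi$, where $0\leq \varphi \leq \pi /2$. Let $q$ be the codimension of $A$. The principal curvatures of $X_\gamma$ are $-\varphi'$, then $q-1$ of the form $(r^{-1}+O(1))\sin \varphi$, and the rest of the form $O(1)\sin \varphi$. The Gauss equation gives
$$\scal (X_\gamma )=\scal (X)+(q-1)\frac{\sin \varphi}{r}\left( (q-2+O(r))\frac{\sin \varphi}{r}-(2+O(r))\varphi' \right) .$$
Since $q\geq 3$, there is an $r_0>0$, common to all the pairs, such that the last term is non-negative whenever
\begin{equation} \label{curve}
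r\leq r_0 \qquad \textrm{and} \qquad 0\leq \varphi'\leq \frac{\sin \varphi}{4r}.
\end{equation}

Fix a cut-off function $\beta (r)$, equal to $1$ for $r\leq r_0/2$ and to $0$ for $r\geq r_0$. For small $\delta$, define the curve by
$$\sin \varphi =\beta (r)(\delta /r)^{1/4}.$$
Note that $\varphi'=-d(\sin \varphi )/dr$. On the interval $r_0/2\leq r\leq r_0$ both $\sin \varphi$ and $\varphi'$ are $O(\delta^{1/4})$, so the scalar curvature remains positive. For $r\leq r_0/2$ we have $\varphi'=\sin \varphi /4r$, so (\ref{curve}) holds, and $\varphi$ reaches $\pi /2$ at $r=\delta$.

Near that point, multiply the right hand side of the equation $\varphi'=\sin \varphi /4r$ by a function which falls quickly from $1$ to $0$. By the intermediate value theorem we can position this function so that the final angle is exactly $\pi /2$. Condition (\ref{curve}) still holds, and the final radius $\varepsilon$ is close to $\delta$.
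\end{proof}

\begin{lemma} \label{attach}
Let $\nu$ be a Euclidean $G$-vector bundle, of rank at least three, over a $G$-manifold $\Sigma$. Let $N'$ be obtained from a $G$-manifold $N$ by attaching the disc bundle $D(\nu )$ along an equivariant embedding of $D(\nu |_{\partial \Sigma})$ in $\partial N$, as a tubular neighbourhood of $\partial \Sigma$. If $DN$ has a doubly positive metric, then so does $DN'$.
\end{lemma}

\begin{proof}
Write $A=\partial \Sigma$, and let $g$ be the given metric. The hypersurface $\partial N$ is totally geodesic in $DN$, and the normal bundles of $A$ in $\partial N$ and $DN$ are $\nu |_A$ and $\nu |_A\oplus \R$. By uniqueness of equivariant tubular neighbourhoods, we can take the attaching map to be the normal exponential map.

The double $DN'$ is obtained by removing a tube around $A$ from $DN$ and gluing in the sphere bundle $S(\nu \oplus \R )$ over $\Sigma$. The group $\Z /2$ acts on this bundle by reflection in $\R$, with fixed set $S(\nu )$.

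Apply lemma \ref{bend} to the pairs $(DN,A)$ and $(\partial N,A)$. The hypersurface $(DN)_\gamma$ is invariant under $G\times \Z /2$, and the fixed set of $\Z /2$ is $(\partial N)_\gamma$. Both have positive scalar curvature. They end in cylinders over the tubes of radius $\varepsilon$, with the metrics induced by $g$.

Extend the metric on $A$, and the normal connection on $\nu |_A$, to an invariant metric on $\Sigma$ and an invariant metric connection on $\nu$, both products near $A$. These define a $G\times \Z /2$-invariant connection metric $\bar g$ on the total space of $\nu \oplus \R$, with flat fibres. Over $A$, the metrics $g$ and $\bar g$ agree along the zero section.

Consider either $\bar g$ over $\Sigma$, or one of the metrics $(1-s)g+s\bar g$ over $A$. Choose coordinates $x$ on the base which are orthonormal at $x=0$, and orthonormal fibre coordinates $v$. Substitute $(x,v)=\varepsilon (x',v')$ and multiply the metric by $\varepsilon^{-2}$. As $\varepsilon \rightarrow 0$, the result converges to the Euclidean metric in $C^\infty$ on bounded sets, uniformly in $s$ and in the centre of the chart. Thus, if $\nu$ has rank $q$, the rescaled sphere bundle of radius $\varepsilon$ converges to the product of a Euclidean space with the unit sphere $S^q$. The fixed set of $\Z /2$ converges to the product with $S^{q-1}$. Since $q\geq 3$, both have positive scalar curvature when $\varepsilon$ is small.

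We therefore have a path of invariant metrics on the tube, from the one induced by $g$ to the one induced by $\bar g$, which has positive scalar curvature on the tube and on its fixed set. Traversing the path slowly along a long cylinder preserves both conditions. We close the cylinder with the sphere bundle of radius $\varepsilon$ over $\Sigma$, carrying the metric induced by $\bar g$. The result is a doubly positive metric on $DN'$. If $A$ is empty, only this last piece is needed.
\end{proof}

\begin{theorem} \label{split}
Let $Z$ be a closed $G$-manifold in which the fixed set of every non-trivial element has codimension at least three. Then $Z$ is the union of $G$-manifolds $N$ and $W$ along their common boundary, where $G$ acts freely on $W$, and $N$ has an invariant metric of positive scalar curvature which is a product near the boundary.
\end{theorem}

\begin{proof}
Suppose we have a decomposition $Z=N\cup W$ in which $DN$ has a doubly positive metric. To begin with, we take $N$ to be empty.

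If the action on $W$ is not free, choose a stabiliser $H$ of largest order among those occurring in $W$. Let $\Sigma$ be the set of points of $W$ whose stabiliser is conjugate to $H$. By maximality, $\Sigma$ is the disjoint, locally finite union of the fixed sets of the conjugates of $H$. It is thus an invariant submanifold of codimension at least three, closed as a subset. It is a product in an invariant collar of $\partial W$.

Transfer an invariant tubular neighbourhood of $\Sigma$ from $W$ to $N$, and round the corners. By lemma \ref{attach}, the double of the new $N$ has a doubly positive metric. The new $W$ has fewer conjugacy classes of non-trivial stabilisers. After finitely many steps the action on $W$ is free, and we apply lemma \ref{collar}.
\end{proof}

\section{Assembly} \label{assembly}

\subsection{Cutting and Pasting}

Let $Z=N\cup W$ be as in theorem \ref{split}, and suppose that $Z$ is spin of dimension $d$. The quotient $W/G$ is a compact spin manifold. It has a map to $BG$ classifying the covering $W$, and its boundary has a metric of positive scalar curvature. It therefore defines a class $[W/G]\in R_d(G)$.

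\begin{proposition} \label{paste}
We have $\theta [W/G]=\mu [Z]$.
\end{proposition}

\begin{proof}
Extend the metric on $N$ invariantly over $Z$, as a product near $\partial W$. Let $C_-$ and $C_+$ be the two halves of the cylinder $\R \times \partial W$. Form the complete spin manifolds
$$X_1=W\cup N, \qquad X_2=C_-\cup C_+, \qquad X_3=W\cup C_+, \qquad X_4=C_-\cup N.$$
Each contains the same product neck around the dividing hypersurface, with coordinate $t$.

Choose a smooth function $\alpha (t)$, equal to $0$ near the left end of the neck and to $\pi /2$ near the right end. Define a unitary
$${\cal E}(X_1)\oplus {\cal E}(X_2)\rightarrow {\cal E}(X_3)\oplus {\cal E}(X_4)$$
by the formula
$$(s_1,s_2)\mapsto (s_1\cos \alpha +s_2\sin \alpha ,\ -s_1\sin \alpha +s_2\cos \alpha )$$
on the neck, and by the resulting identifications on either side. This unitary is even and Clifford-linear. It intertwines the Dirac operators up to an invariant bundle endomorphism supported in the neck. By property (d),
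$$\ind (X_1)+\ind (X_2)=\ind (X_3)+\ind (X_4).$$

The manifolds $X_2$ and $X_4$ have uniformly positive scalar curvature, so their indices vanish by (e). Finally, $\ind (X_1)=\mu [Z]$ by (f), and $\ind (X_3)=\theta [W/G]$ by definition.
\end{proof}

\subsection{The Image of the Index Map}

Theorem \ref{main} is a consequence of the following statement.

\begin{theorem} \label{final}
Let $x\in KO_n^G(\uE G)$. Then for every sufficiently large $d\equiv n \bmod 8$, the class $\mu (x)$ lies in the image of
$$\theta \colon R_d(G)\rightarrow KO_n(C^\ast G).$$
\end{theorem}

\begin{proof}
Write $x=f_\ast [Z]$ as in theorem \ref{cycles}, with $Z$ of dimension $d$. Naturality of assembly gives $\mu (x)=\mu [Z]$. Decompose $Z$ by theorem \ref{split}. Then $\mu (x)=\theta [W/G]$ by proposition \ref{paste}.
\end{proof}

For the first application, let $M$ be a compact connected spin manifold without boundary, of dimension at least five, with fundamental group $G$ and a metric $g_0$ of positive scalar curvature. Stolz's classification theorem \cite{St2,RS} states that
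$$g\mapsto [M\times [0,1],\ g_0\sqcup g]$$
is a bijection from the concordance classes of metrics of positive scalar curvature on $M$ to $R_{\dim M+1}(G)$. Its composite with $\theta$ is called the {\em index difference}.

\begin{corollary} \label{concord}
Suppose that $\mu$ is surjective and that the groups $KO_n(C^\ast G)$ are finitely generated. Then there is an integer $d_0$, depending only on $G$, such that $\theta \colon R_d(G)\rightarrow KO_d(C^\ast G)$ is surjective for all $d\geq d_0$. If $M$ and $g_0$ are as above and $\dim M\geq d_0$, every element of $KO_{\dim M+1}(C^\ast G)$ is the index difference of a metric of positive scalar curvature on $M$.
\end{corollary}

\begin{proof}
Apply theorem \ref{final} to finitely many generators in each of the eight degrees, and then use the classification theorem.
\end{proof}

With the reduced algebra, the hypotheses hold for all finite, crystallographic and hyperbolic groups, since these have cocompact models for $\uE G$.

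\begin{example}
Let $G$ be the symmetric group on three letters, so that
$$KO_1(\R G)\cong (\Z /2)^3.$$
Theorem \ref{rational} gives no information about this group. By a transfer argument, the indices of manifolds without boundary come from $KO_1(\R [\Z /2])$, and so account for at most four of its elements. Corollary \ref{concord} shows that all eight occur as index differences whenever $\dim M$ is a sufficiently large multiple of $8$.
\end{example}

For the second application we use the reduced algebra. The analytic structure groups $S_n(G)$ of Higson and Roe lie in an exact sequence
$$KO_{n+1}(C^\ast G)\stackrel{\partial}{\longrightarrow} S_n(G)\longrightarrow KO_n(BG)\longrightarrow KO_n(C^\ast G).$$
A compact spin $n$-manifold without boundary, with a map to $BG$ and a metric of positive scalar curvature, has a {\em higher rho-invariant} in $S_n(G)$. This lifts its fundamental class, and $\partial \theta (W,f,g)$ is the rho-invariant of the boundary of $W$; see \cite{PS,XY}, and \cite{Ze} for the real case.

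We also use Stolz's stable existence theorem \cite{St3}: if $\mu$ is injective, and $M$ is a compact connected spin manifold without boundary, with fundamental group $G$ and vanishing index in $KO_\ast (C^\ast G)$, then some product $M\times B^k$ has a metric of positive scalar curvature.

\begin{corollary}
Let $G$ be a finitely presented group for which $\mu$ is an isomorphism. Then $S_n(G)$ is generated by the higher rho-invariants of metrics of positive scalar curvature in dimensions congruent to $n$ modulo $8$.
\end{corollary}

\begin{proof}
Let $s\in S_n(G)$. By theorem \ref{cycles} with $X=EG$, the image of $s$ in $KO_n(BG)$ is represented by a spin manifold $M$ of large dimension. After surgery, we can assume that $M$ is connected with fundamental group $G$. Its index vanishes by exactness, so some product $M\times B^k$ has a metric of positive scalar curvature.

Subtract the rho-invariant of this metric from $s$. The difference has the form $\partial a$. By theorem \ref{final}, we have $a=\theta (W,f,g)$ for some cycle, and then $\partial a$ is the rho-invariant of the boundary of $W$.
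\end{proof}

So for these groups, once Bott stabilisation is allowed, every index difference and every rho-invariant that $K$-theory permits is produced by actual metrics.

\end{document}
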